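# Positive Einstein metrics on connected sums of $\mathbb S^2\times\mathbb S^{n-2}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the connected sum of any number of copies of $\mathbb S^2\times\mathbb S^{n-2}$ carries infinitely many positive Einstein metrics if $n=5$ or $n\ge7$. In odd dimensions we also treat the non-spin connected sums. The metrics come from a surgery theorem for positive Einstein manifolds with a free circle action, in which Schwarzschild metrics are glued into large cyclic quotients. The same theorem gives Page-type metrics on sphere bundles over $\mathbb{CP}^m$ with arbitrarily large twisting.

## 1. Introduction

A metric $g$ with $\mathrm{Ric}(g)=\Lambda g$ is called *Einstein*, and *positive Einstein* when the constant $\Lambda$ is positive. This article concerns the existence of such metrics on connected sums.

Page [Pa] found one on $\mathbb{CP}^2\sharp\overline{\mathbb{CP}}^2$ and Böhm [Bö] found one on $\mathbb{HP}^2\sharp\overline{\mathbb{HP}}^2$. Chi [Ch] settled the case of $\mathbb{HP}^{m+1}\sharp\overline{\mathbb{HP}}^{m+1}$ for every $m\ge 2$. These metrics are of cohomogeneity one, a condition that bounds the Betti numbers in terms of the dimension. Positive Ricci curvature imposes no such bound: Sha and Yang [SY] constructed it on arbitrarily long connected sums of $\mathbb S^p\times\mathbb S^q$ with $p,q\ge2$.

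It is natural to ask whether these manifolds are Einstein. For sums of $\mathbb S^2\times\mathbb S^3$ the answer is yes, by Sasaki–Einstein geometry [Ko, BG]. For sums of $\mathbb S^2\times\mathbb S^2$ it was recently answered affirmatively by Ozuch [Oz], Li–Sun [LS], Broder–Lafuente [BL] and Chu–Stern [CS], using a torus action of cohomogeneity two. A single product $\mathbb S^2\times\mathbb S^{n-2}$ with $n$ odd has infinitely many Einstein metrics [WZ]. For $n\ge6$ we know of no Einstein metric in the literature on a sum of two or more copies.

Let $\mathbb S^2\tilde\times\mathbb S^{n-2}$ be the non-trivial sphere bundle over $\mathbb S^2$.

**Theorem 1.1.** *Let $k\ge0$, and let $n=5$ or $n\ge7$. Then $\sharp_{k+1}(\mathbb S^2\times\mathbb S^{n-2})$ carries infinitely many pairwise non-homothetic positive Einstein metrics. If $n$ is odd, the same holds for $(\mathbb S^2\tilde\times\mathbb S^{n-2})\,\sharp_k(\mathbb S^2\times\mathbb S^{n-2})$.*

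Together with the four-dimensional results, this answers the question for $p=2$ in every dimension except six. We do not settle $n=6$ with $k\ge1$; see Remark 5.4.

Our main tool is a surgery theorem. Let $(P^n,\bar g)$ be a closed Einstein manifold with $\Lambda>0$ and a free isometric circle action whose orbits all have length $\ell$. Then $\bar g=g_B+\theta^2$, where $B=P/\mathbb S^1$ and $\theta$ is a connection form. Let $\mathsf G$ be a compact group of isometries of $P$ containing the circle as a normal subgroup. Let $F\subset B$ be a closed $\mathsf G$-invariant submanifold with components $F_i$. We write $\Delta_L$ for the Lichnerowicz Laplacian and consider two conditions.

- **(H1)** Each $F_i$ has codimension $c_i\ge3$ and lies in one $\mathsf G$-orbit. The isotropy group of a point of $F_i$ fixes no non-zero normal vector.
- **(H2)** On $P$ there is no non-zero $\mathsf G$-invariant Killing field, and no non-zero $\mathsf G$-invariant symmetric 2-tensor with $\Delta_Lh=2\Lambda h$.

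Remove from $P/\mathbb Z_N$ the part lying over an open tubular neighborhood of $F$, and collapse each circle in the resulting boundary to a point. Call this closed manifold $M_N(F)$. If $F$ is finite, it is the result of surgery on finitely many orbits.

**Theorem 1.2.** *Assume (H1) and (H2). For all large $N$, the manifold $M_N(F)$ carries a $\mathsf G$-invariant metric with $\mathrm{Ric}=\Lambda g$ and volume $O(1/N)$.*

Page's metric lives on the sphere bundle of $\mathcal O(1)\oplus\mathbb R$ over $\mathbb{CP}^1$. It was generalized to the sphere bundles of $\mathcal O(N)\oplus\mathbb R^j$ over $\mathbb{CP}^m$ for small $N$ in [BB, LPP]. Theorem 1.2 reaches the opposite range.

**Theorem 1.3.** *Let $m\ge1$ and $j\ge3$. For all large $N$, the sphere bundle of $\mathcal O(N)\oplus\mathbb R^j$ over $\mathbb{CP}^m$ carries a positive Einstein metric of cohomogeneity one.*

Filling in a short circle with a black hole metric goes back to Anderson's Dehn filling for $\Lambda<0$ [An]. Gluing of Ricci-flat models also enters [LS], and the topological operation is the one used in [SY]. In our setting the curvature of the circle bundle already sustains the Einstein constant, so that finitely many black holes are only a small perturbation. In even dimensions the Gregory–Laflamme instability [GL] produces resonances. We avoid them by choosing $N$ in spectral gaps, as Mahmoudi, Mazzeo and Pacard do for constant mean curvature tubes [MMP].

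Section 2 constructs approximate solutions, and Section 3 estimates the linearized operator. Section 4 proves Theorems 1.2 and 1.3, and Theorem 1.1 for odd $n$. Section 5 treats even $n$. The Appendix determines the zero modes of the Schwarzschild metric.

## 2. Approximate solutions

Constants $C$ never depend on $N$. We put $\varepsilon=1/N$.

For $c\ge3$, the Riemannian Schwarzschild manifold $\mathcal S_c\cong\mathbb R^2\times\mathbb S^{c-1}$ has the metric
$$
u^2d\tau^2+\Omega^2|dy|^2,\qquad u=\frac{1-\mu}{1+\mu},\qquad \Omega=(1+\mu)^{\frac2{c-2}},\qquad \mu=|y|^{2-c}. \tag{2.1}
$$
Here $y\in\mathbb R^c$ with $|y|\ge1$, and $\tau$ has period $\ell_c=2^{2/(c-2)}\,4\pi/(c-2)$. The $\tau$-circle closes smoothly at the horizon $|y|=1$. The metric is complete and Ricci-flat, with curvature $O(|y|^{-c})$.

Fix a component $F_i$ and put $\varepsilon_i=\varepsilon\ell/\ell_{c_i}$. Identify a neighborhood of $F_i$ with a disc bundle in its normal bundle. Let $y$ be the normal vector and $r=|y|$. Parallel transport along normal geodesics identifies $P$ over this neighborhood with the pull-back of $P|_{F_i}$. Let $\theta_i$ be the pull-back of $\theta|_{F_i}$. Define
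$$
g_i=g_{F_i}+\Omega^2|\nabla y|^2+u^2\theta_i^2,\qquad r\ge\varepsilon_i, \tag{2.2}
$$
where $\nabla$ is the normal connection and $u,\Omega$ are as in (2.1) with $\mu=(\varepsilon_i/r)^{c_i-2}$.

The orbits in $P/\mathbb Z_N$ have length $\varepsilon\ell=\varepsilon_i\ell_{c_i}$. Hence $g_i$ is a smooth connection metric on a bundle over $F_i$ whose fiber is $\mathcal S_{c_i}$ scaled by $\varepsilon_i$.

Let $g_i^0$ be the metric (2.2) with $\mu=0$. Then $\bar g-g_i^0=O(r^\kappa)$ with $\kappa=1$. We may take $\kappa=2$ if $P=P_1\times P_2$ is a Riemannian product, the circle acts on $P_1$, and $F_i=(P_1/\mathbb S^1)\times\{\mathrm{pt}\}$.

Fix a small $r_0>0$ and a cutoff $\chi$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Define a $\mathsf G$-invariant metric $g_N$ on $M_N(F)$ by
$$
g_N=\bar g+\chi(r/r_0)\,(g_i-g_i^0)-\chi(r/2\varepsilon_i)\,(\bar g-g_i^0) \tag{2.3}
$$
near $F_i$, and by $g_N=\bar g$ elsewhere. It equals $g_i$ where $r\le2\varepsilon_i$, so it is smooth.

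Extend $r$ to an invariant positive function of size one away from $F$. Fix $\alpha\in(0,1)$. Let $|h|_m(x)$ be the scale-invariant $C^{m,\alpha}$ norm of a tensor on a ball around $x$ whose radius is a small fixed multiple of $r(x)$. We compute it after unwrapping the circle. At this scale the unwrapped balls have uniformly bounded geometry, so Schauder estimates hold uniformly. All $O(\cdot)$ estimates are meant in these norms.

**Lemma 2.1.** *The tensor $\mathrm{Ric}(g_N)-\Lambda g_N$ is supported in $\{r\le2r_0\}$. Near $F_i$ it satisfies*
$$
r^2\,|\mathrm{Ric}(g_N)-\Lambda g_N|_0\le C\,r^\kappa(\varepsilon/r)^{c_i-2}.
$$

*Proof.* The metrics $g_i$ and $g_i^0$ are Riemannian submersions over $F_i$ with totally geodesic Ricci-flat fibers, and they use the same connection. By O'Neill's formulas [Be, Chapter 9], their Ricci tensors are algebraic expressions in $\mathrm{Ric}(F_i)$, the curvature of the connection and its divergence, and the fiber metric. The Killing fields generating the structure group have bounded length. Therefore $\mathrm{Ric}(g_i)=O(1)$, and $\mathrm{Ric}(g_i)-\mathrm{Ric}(g_i^0)=O(\mu)$ for $r\ge2\varepsilon_i$.

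For $r\le4\varepsilon_i$ we have $g_N-g_i=O(r^\kappa)$, which gives the claim. For $4\varepsilon_i\le r\le r_0$ we have $g_N=\bar g+\gamma$ with $\gamma=g_i-g_i^0=O(\mu)$. Since $\bar g-g_i^0=O(r^\kappa)$,
$$
\mathrm{Ric}(\bar g+\gamma)-\mathrm{Ric}(\bar g)=\mathrm{Ric}(g_i)-\mathrm{Ric}(g_i^0)+O(r^{\kappa-2}\mu)=O(r^{\kappa-2}\mu).
$$
For $r\ge r_0$ we have $g_N-\bar g=O(\varepsilon^{c_i-2})$. ∎

## 3. Linearization

The following is a Riemannian version of the linearized black hole uniqueness theorem of Ishibashi and Kodama [IK]. A proof is given in the Appendix.

**Lemma 3.1.** *Let $h$ be a circle-invariant tensor on $\mathcal S_c$ with $\Delta_Lh=0$ and $h=O(|y|^{-\delta})$ for some $\delta>0$.*

*(a) If $h$ is a function or a 1-form, then $h=0$.*

*(b) If $h$ is a symmetric 2-tensor, then $h$ is invariant under $\tau\mapsto-\tau$ and lies in a sum of copies of the standard representation $\mathbb R^c$ of $O(c)$.*

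Choose exponents $\delta_i\in(0,c_i-2)$, equal for components related by $\mathsf G$. Let $w$ be an invariant weight that equals $r^{-\delta_i}$ near $F_i$ and is of size one elsewhere. Put $\|h\|_m=\sup w^{-1}|h|_m$. With respect to $g_N$, define
$$
L=\Delta_L-2\Lambda\ \text{ on symmetric 2-tensors},\qquad L=\nabla^*\nabla-\Lambda\ \text{ on 1-forms}.
$$

**Proposition 3.2.** *Assume (H1) and (H2). For large $N$, every $\mathsf G$-invariant symmetric 2-tensor or 1-form on $M_N(F)$ satisfies*
$$
\|h\|_2\le C\,\|r^2Lh\|_0. \tag{3.1}
$$

*Proof.* Suppose not. By the Schauder estimates there are $N\to\infty$, invariant tensors $h_N$ and points $x_N$ such that
$$
\sup w^{-1}|h_N|=w^{-1}|h_N|(x_N)=1,\qquad \|h_N\|_2\le C,\qquad\|r^2Lh_N\|_0\to0.
$$
After passing to a subsequence, one of three cases occurs. Each produces a non-zero limit $h$, which we show must vanish.

*Case 1: $r(x_N)$ is bounded below.* Lift $h_N$ to $P$. The limit is invariant and solves $Lh=0$ for $\bar g$ away from the preimage of $F$. It is $O(r^{-\delta_i})$ near the preimage of $F_i$. Since $\delta_i<c_i-2$, a cutoff argument shows that $h$ is a weak solution on all of $P$, hence smooth.

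If $h$ is a 2-tensor, it vanishes by (H2). If $h$ is a 1-form, then $\Delta_Lh=2\Lambda h$. The symmetrized derivative $\delta^*$ commutes with $\Delta_L$ on an Einstein manifold, so (H2) gives first $\delta^*h=0$ and then $h=0$.

*Case 2: $r(x_N)\to0$ and $r(x_N)/\varepsilon\to\infty$.* Rescale by $r(x_N)$, unwrap the circle and normalize. The components of $h$ are harmonic on $(\mathbb R^{c_i}\setminus0)\times\mathbb R^{n-c_i}$ and bounded by $|y|^{-\delta_i}$. They extend harmonically across $y=0$. The mean value property on large balls shows that they vanish.

*Case 3: $r(x_N)/\varepsilon$ is bounded.* Rescale by $\varepsilon_i$ and normalize. The limit lives on $\mathcal S_{c_i}\times\mathbb R^f$, where $f=\dim F_i$. It is circle-invariant, solves $\Delta_Lh=0$ and is $O(|y|^{-\delta_i})$.

Every vector tangent to $F_i$ is induced by a Killing field from $\mathsf G$. After subtracting a multiple of the circle generator and multiplying by $\varepsilon_i$, this field converges to the corresponding translation of $\mathbb R^f$. So $h$ is translation invariant.

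Thus $h$ splits into functions, 1-forms and a symmetric 2-tensor on $\mathcal S_{c_i}$, all annihilated by $\Delta_L$. The functions and 1-forms vanish by Lemma 3.1(a). The 2-tensor is invariant under the isotropy group, which fixes no non-zero vector of $\mathbb R^{c_i}$. It vanishes by Lemma 3.1(b). ∎

The operator $L$ is elliptic and formally self-adjoint, and it commutes with $\mathsf G$. So (3.1) implies that it is invertible on invariant tensors.

## 4. Existence of the Einstein metrics

*Proof of Theorem 1.2.* Take all $\delta_i=\frac12$. Let $\beta=\delta+\frac12d\,\mathrm{tr}$ be the Bianchi operator of $g_N$. For $g=g_N+h$, consider the equation
$$
\mathrm{Ric}(g)-\Lambda g+\delta_g^*\beta(h)=0. \tag{4.1}
$$
Its left side equals $\mathrm{Ric}(g_N)-\Lambda g_N+\frac12Lh+Q(h)$. As long as $|h|_2$ and $|\tilde h|_2$ are small, the remainder satisfies
$$
r^2|Q(h)-Q(\tilde h)|_0\le C\,(|h|_2+|\tilde h|_2)\,|h-\tilde h|_2. \tag{4.2}
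$$

Since $w\le C\varepsilon^{-1/2}$, the map $r^2Q$ has Lipschitz constant at most $C\varepsilon^{-1/2}\rho$ on the ball $\|h\|_2\le\rho$. By Lemma 2.1,
$$
\|r^2(\mathrm{Ric}(g_N)-\Lambda g_N)\|_0\le C\varepsilon.
$$
Proposition 3.2 and the contraction principle give an invariant solution of (4.1) with $\|h\|_2\le C\varepsilon$. In particular $\sup|h|_2\le C\varepsilon^{1/2}$. The solution is smooth by elliptic regularity.

Put $V=\beta(h)$. Applying the Bianchi operator of $g$ to (4.1) gives
$$
\nabla_g^*\nabla_gV-\mathrm{Ric}_g(V)=0.
$$
In the norms of (3.1), this operator differs from $L$ by at most
$$
C\sup\big(|h|_2+r^2|\mathrm{Ric}(g_N)-\Lambda g_N|_0\big),
$$
which tends to zero. So $V=0$, and $g$ is Einstein. Its volume is comparable to that of $g_N$, which is $O(1/N)$. ∎

**Remark 4.1.** If $\kappa=2$ and $c_i\ge5$ for all $i$, the weighted error is $O(\varepsilon^{5/2})$. The solution then satisfies $|h|_2\le C\varepsilon^{5/2}r^{-1/2}$.

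The next two lemmas verify the spectral condition and identify the manifolds.

**Lemma 4.2.** *Let $P$ be a round sphere of dimension at least three, or an Einstein product of two such spheres. Then $2\Lambda$ is not an eigenvalue of $\Delta_L$ on symmetric 2-tensors.*

*Proof.* On trace-free tensors tangent to one factor $\mathbb S^a$ we have $\Delta_L=\nabla^*\nabla+\frac{2a}{a-1}\Lambda>2\Lambda$. On mixed tensors $\Delta_L=\nabla^*\nabla+2\Lambda$, and there are no parallel mixed tensors.

On functions times the metric of a factor, $\Delta_L$ acts as the scalar Laplacian. On $\mathbb S^a$ its eigenvalues are $0$, then $\frac a{a-1}\Lambda\in(\Lambda,2\Lambda)$, then numbers larger than $2\Lambda$. Neither one of these nor a sum of two equals $2\Lambda$. ∎

Let $B_F$ be $B$ with an open tubular neighborhood of $F$ removed. Then $M_N(F)$ is the boundary of the disc bundle over $B_F$ associated with $P/\mathbb Z_N$.

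**Lemma 4.3.** *Let $F\neq\emptyset$, and let $X\subset B\setminus F$ consist of $k$ points. Then $M_N(F\cup X)\cong M_N(F)\,\sharp_k(\mathbb S^2\times\mathbb S^{n-2})$.*

*Proof.* The manifold $B_F$ is connected and has non-empty boundary. Removing an interior ball therefore amounts to a boundary connected sum with $\mathbb S^{n-2}\times[0,1]$, and the disc bundle is trivial over this summand. So the disc bundle changes by a boundary connected sum with $\mathbb S^{n-2}\times D^3$. Now take boundaries. ∎

*Proof of Theorem 1.3.* Let $P=\mathbb S^{2m+1}\times\mathbb S^j$, with the Hopf action on the first factor, and let $F=\mathbb{CP}^m\times\{\mathrm{pt}\}$. Let $\mathsf G$ be generated by $U(m+1)$, complex conjugation, and the stabilizer $O(j)$ of the point.

Condition (H1) is clear. The only Killing fields invariant under $U(m+1)\times O(j)$ are multiples of the Hopf field, and conjugation reverses that field. With Lemma 4.2 this gives (H2).

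Since $B_F=\mathbb{CP}^m\times D^j$, the manifold $M_N(F)$ is the stated sphere bundle. The group $\mathsf G$ acts on it with cohomogeneity one. ∎

For $k\ge1$, let $X_k$ be a set of $k$ equally spaced points on the equator of $\mathbb S^2=\mathbb{CP}^1$. Let $\Gamma_k\subset O(3)$ be generated by the reflections in the equator and in the meridians through $X_k$. The stabilizer of a point of $X_k$ fixes no non-zero tangent vector, and $\Gamma_k$ fixes no non-zero Killing field of $\mathbb S^2$. Each reflection is induced by an anti-unitary map of $\mathbb C^2$. We put $X_0=\emptyset$ and $\Gamma_0=\Gamma_1$.

*Proof of Theorem 1.1 for odd $n$.* Write $n=2m+1$ with $m\ge2$. Let $P$ be the unit sphere of $\mathbb C^2\oplus\mathbb C^{m-1}$ with the Hopf action. Then $B=\mathbb{CP}^m$ contains the disjoint subspaces $\mathbb{CP}^1$ and $\mathbb{CP}^{m-2}$. Take
$$
F=\mathbb{CP}^{m-2}\cup X_k.
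$$
Let $\mathsf G$ be generated by the Hopf circle, by $U(m-1)$, and by the anti-unitary lifts of the generators of $\Gamma_k$, extended by conjugation on $\mathbb C^{m-1}$.

The codimensions are $4$ and $2m$. The group $U(m-1)$ is transitive on $\mathbb{CP}^{m-2}$, and its center rotates the normal spaces. At a point of $X_k$, a fixed vector must be tangent to $\mathbb{CP}^1$, and hence is zero. So (H1) holds.

An invariant Killing field lies in $\mathfrak{su}(2)\oplus\mathfrak u(1)\oplus\mathfrak u(1)$. Anti-unitary elements reverse the last two summands, and $\Gamma_k$ fixes nothing in the first. With Lemma 4.2 this gives (H2).

The complement of a tubular neighborhood of $\mathbb{CP}^{m-2}$ is the disc bundle of $\mathcal O(1)^{\oplus(m-1)}$ over $\mathbb{CP}^1$. Hence $M_N(\mathbb{CP}^{m-2})$ is the sphere bundle of
$$
\mathcal O(1)^{\oplus(m-1)}\oplus\mathcal O(-N)\longrightarrow\mathbb S^2.
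$$
This is $\mathbb S^2\times\mathbb S^{n-2}$ if $N+m-1$ is even, and $\mathbb S^2\tilde\times\mathbb S^{n-2}$ otherwise. Apply Lemma 4.3 and Theorem 1.2, and let $N\to\infty$ with fixed parity. The Einstein constant stays fixed while the volume tends to zero, so infinitely many of the metrics are pairwise non-homothetic. ∎

## 5. Resonance along the two-sphere

Let $n=j+3$ with $j\ge5$. Take $P=\mathbb S^3\times\mathbb S^j$, so that $B=\mathbb S^2\times\mathbb S^j$. Let $p^\pm$ be antipodal points of $\mathbb S^j$, and put
$$
F_0=\mathbb S^2\times\{p^+\},\qquad X=X_k\times\{p^-\},\qquad F=F_0\cup X.
$$
For even $N$, the bundle $\mathcal O(N)\oplus\mathbb R^j$ over $\mathbb S^2$ is trivial. By Lemma 4.3,
$$
M_N(F)\cong\sharp_{k+1}(\mathbb S^2\times\mathbb S^{n-2}). \tag{5.1}
$$

Let $\mathsf G$ be generated by the circle, by $O(j)$, and by the lifts of $\Gamma_k$. As before, (H2) holds, and (H1) holds at the points of $X$. However, $\mathsf G$ is not transitive on $F_0$, so Case 3 of Proposition 3.2 needs a new argument.

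### 5.1. The approximate metric

In this section $\varepsilon$ denotes the horizon radius $\varepsilon_0$ of $F_0$, which is a fixed multiple of $1/N$.

The proof of Theorem 1.3 with $m=1$ gives a $\mathsf G$-invariant Einstein metric $\hat g$ on $M_N(F_0)$. By Remark 4.1 and (2.3), it differs from the model (2.2) by $O(r^2)$ near $F_0$. Near $X$ it differs from $\bar g$ by $O(\varepsilon^{5/2})$.

Define $g_N$ on $M_N(F)$ by applying (2.3) at the points of $X$, with $\hat g$ in place of $\bar g$. The proof of Lemma 2.1 applies with $\kappa=1$, and the error is supported near $X$.

We use the exponent $\frac12$ at $F_0$. At $X$, where the codimension is $j+2$, we use the exponent $3$. Then
$$
\|r^2(\mathrm{Ric}(g_N)-\Lambda g_N)\|_0\le C\varepsilon^4. \tag{5.2}
$$

### 5.2. The negative modes

Consider $\Delta_L$ on the tensors of $\mathcal S_j$ that are invariant under the circle and $O(j)$. Its curvature term is $O(|y|^{-j})$, so its negative spectrum consists of finitely many eigenvalues $-\lambda_1,\dots,-\lambda_q$. They occur only on 2-tensors; compare [GPY]. The orthonormal eigentensors $e_1,\dots,e_q$ decay exponentially.

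We regard 2-tensors as endomorphisms, so that rescaling does not change their size. For $\psi:\mathbb S^2\to\mathbb R^q$ put
$$
E\psi=\chi(r/r_0)\sum_a\psi_ae_a,
$$
where $e_a$ is placed on the fibers of (2.2). Let $\pi h:\mathbb S^2\to\mathbb R^q$ consist of the $L^2$ products of $h$ with $\chi(r/r_0)e_a$ on the rescaled fibers. The matrix $\pi E$ is the identity up to an exponentially small error. We adjust $\pi$ so that $\pi E=I$.

**Lemma 5.1.** *Estimate (3.1) holds for all invariant 1-forms, and for all invariant 2-tensors with $\pi h=0$.*

*Proof.* Only Case 3 at $F_0$ is new. The limit $h$ solves $\Delta_Lh=0$ on $\mathcal S_j\times\mathbb R^2$ and is $O(|y|^{-1/2})$. It is invariant under the circle and $O(j)$, and it is orthogonal to the $e_a$ on every slice.

Let $\eta$ be a compactly supported invariant tensor on $\mathcal S_j$, and let $\eta^\perp$ be its projection orthogonal to the $e_a$. On this orthogonal complement $\Delta_L\ge0$. So for $\xi\in\mathbb R^2\setminus0$ the tensor
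$$
v_\xi=(\Delta_L+|\xi|^2)^{-1}\eta^\perp
$$
is well defined and smooth in $\xi$. It decays exponentially together with its $\xi$-derivatives, locally uniformly in $\xi$.

Let $\varphi$ have Fourier transform $\hat\varphi\in C_c^\infty(\mathbb R^2\setminus0)$. Then $v=\int e^{i\xi\cdot x}\hat\varphi(\xi)\,v_\xi\,d\xi$ decays rapidly on $\mathcal S_j\times\mathbb R^2$, and $\Delta_Lv$ is a constant multiple of $\varphi\,\eta^\perp$. Integration by parts gives
$$
\int\langle h,\varphi\,\eta\rangle=\int\langle h,\varphi\,\eta^\perp\rangle=0.
$$
So the Fourier transform of $h$ in $x$ is supported at $0$. Being bounded, $h$ is independent of $x$. Lemma 3.1 and $O(j)$-invariance give $h=0$. ∎

Write $|\psi|_m$ for the supremum of the $C^{m,\alpha}$ norms of $\psi$ at scale $\varepsilon$. Define
$$
(\mathcal D\psi)_a=-\varepsilon^2\Delta_{\mathbb S^2}\psi_a-\lambda_a\psi_a,
$$
where $\Delta_{\mathbb S^2}\le0$ is the Laplacian of the factor $\mathbb S^2\subset B$.

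**Lemma 5.2.** *There are infinitely many even $N$ for which $|\psi|_2\le C\varepsilon^{-3/2}|\mathcal D\psi|_0$ holds for all $\psi$.*

*Proof.* Let $R$ be the radius of $\mathbb S^2$, and define $\nu_a>0$ by $\nu_a(\nu_a+1)=\lambda_aR^2/\varepsilon^2$. Then $\nu_a+\frac12=s_aN+O(1/N)$ for some constants $s_a$. By Dirichlet's approximation theorem, there are infinitely many even $N$ for which every $s_aN$ is within $\frac18$ of an integer. For large $N$ of this kind, $|\sin\pi\nu_a|\ge\frac12$.

On the unit sphere, the inverse of $\Delta+\nu(\nu+1)$ has kernel $P_\nu(-\cos t)/(4\sin\pi\nu)$, where $t$ is the distance and $P_\nu$ is the Legendre function. The classical bounds are
$$
|P_\nu(-\cos t)|\le C(\nu\sin t)^{-1/2}\ \ \text{for } t\ge1/\nu,\qquad |P_\nu(-\cos t)|\le C(1+|\log\nu t|)\ \ \text{for } t\le1/\nu.
$$
So the kernel has $L^1$ norm $O(\nu^{-1/2})$. It follows that $\sup|\psi|\le C\varepsilon^{-2}\varepsilon^{1/2}\sup|\mathcal D\psi|$. The Schauder estimate at scale $\varepsilon$ completes the proof. ∎

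From now on, $N$ is large and chosen as in Lemma 5.2. Decompose
$$
h=h'+E\psi,\qquad\psi=\pi h,\qquad \pi h'=0.
$$
Let $\|\cdot\|_0'$ be the norm $\|\cdot\|_0$ restricted to the neighborhood $r\le2r_0$ of $F_0$. Put
$$
\|h\|_*=\|h'\|_2+\varepsilon^{3/2}|\psi|_2,\qquad \|f\|_{**}=\|r^2f\|_0+\varepsilon^{-1/2}\|r^2f\|'_0.
$$

**Proposition 5.3.** *Every invariant symmetric 2-tensor satisfies $\|h\|_*\le C\|Lh\|_{**}$.*

*Proof.* Near $F_0$, the connection identifies circle-invariant tensors with tensors on $\mathcal S_j\times\mathbb S^2$. After rescaling by $\varepsilon$, the O'Neill tensor of (2.2) is $O(\varepsilon)$ and linear in $d\theta$. The curvature of the base is $O(\varepsilon^2)$. The metric $g_N$ differs from (2.2) by $O(\varepsilon^2(r/\varepsilon)^2)$. Hence
$$
\varepsilon^2L=L_0+\varepsilon L_1+\varepsilon^2L_2,\qquad L_0=-\varepsilon^2\Delta_{\mathbb S^2}+\Delta_L^{\mathcal S_j}. \tag{5.3}
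$$
Here $L_1$ has order one and is linear in $d\theta$, and $L_2$ has order two. At scale $\varepsilon$, their coefficients grow at most polynomially in $r/\varepsilon$. This growth is harmless, since the $e_a$ decay exponentially. Up to exponentially small errors, $L_0E=E\mathcal D$ and $\pi L_0=\mathcal D\pi$.

We claim that $\pi L_1E=0$. The value of $\pi L_1E\psi_a$ at $x\in\mathbb S^2$ is linear in $d\theta(x)$ and in $(\psi_a(x),d\psi_a(x))$. By naturality it is invariant under $O(T_x\mathbb S^2)$ acting on both arguments. A reflection that fixes $d\psi_a(x)$ reverses $d\theta(x)$, so the value is zero.

Put $f=Lh$ and $A=\varepsilon^{1/2}|\psi|_2$. Apply $\pi$ to (5.3), using $\pi h'=0$ and the claim. This gives
$$
\varepsilon^{1/2}|\mathcal D\psi|_0\le C\big(\|r^2f\|_0'+\varepsilon\|h'\|_2+\varepsilon^2A\big). \tag{5.4}
$$
By (5.3) we also have $\|r^2LE\psi\|_0\le C(\varepsilon^{1/2}|\mathcal D\psi|_0+\varepsilon A)$. Apply Lemma 5.1 to $h'$ and use (5.4). After absorbing the term $\varepsilon\|h'\|_2$, we obtain
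$$
\|h'\|_2\le C\big(\|r^2f\|_0+\varepsilon A\big). \tag{5.5}
$$
On the other hand, Lemma 5.2 and (5.4) give
$$
\varepsilon A\le C\big(\varepsilon^{-1/2}\|r^2f\|'_0+\varepsilon^{1/2}\|h'\|_2+\varepsilon^{1/2}\cdot\varepsilon A\big). \tag{5.6}
$$
For small $\varepsilon$, inequalities (5.5) and (5.6) imply the proposition. ∎

### 5.3. Proof of Theorem 1.1 for even $n\ge8$

We solve (4.1) in the norms $\|\cdot\|_*$ and $\|\cdot\|_{**}$. Proposition 5.3 makes $L$ invertible on invariant tensors, with uniformly bounded inverse. The error vanishes near $F_0$, so by (5.2) its norm $\|\cdot\|_{**}$ is $O(\varepsilon^4)$.

Near $F_0$ we have $|h|_2\le C\varepsilon^{-1}r^{-1/2}\|h\|_*$. Elsewhere we have $|h|_2\le Cr^{-3}\|h\|_*$. Since $r\ge C^{-1}\varepsilon$, estimate (4.2) yields
$$
\|Q(h)-Q(\tilde h)\|_{**}\le C\varepsilon^{-3}(\|h\|_*+\|\tilde h\|_*)\,\|h-\tilde h\|_*.
$$
Near $F_0$, the factor $\varepsilon^{-3}$ is the product of $\varepsilon^{-5/2}$, coming from (4.2), and $\varepsilon^{-1/2}$, coming from the definition of $\|\cdot\|_{**}$.

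The contraction principle gives an invariant solution with $\|h\|_*\le C\varepsilon^4$, and hence $\sup|h|_2\le C\varepsilon$. As in the proof of Theorem 1.2, the estimate for 1-forms in Lemma 5.1 shows that $\beta(h)=0$.

So $g_N+h$ is an Einstein metric on the manifold (5.1), with Einstein constant $\Lambda$ and volume $O(1/N)$. This holds for infinitely many $N$, and the theorem follows. ∎

**Remark 5.4.** For $n=6$ we have $j=3$. The expected difference between $\hat g$ and the model (2.2) is then of order $\varepsilon$ rather than $\varepsilon^2$. This shifts the numbers $\nu_a$ by a bounded amount that we do not control, so Lemma 5.2 no longer locates the gaps.

## 6. Appendix: proof of Lemma 3.1

Write $g$ for the metric (2.1), and put $r=|y|$. On functions and 1-forms $\Delta_L=\nabla^*\nabla$. So $|h|$ is subharmonic and tends to zero, which proves (a).

Let $h$ be a 2-tensor. Applying (a) to its trace and divergence shows that both vanish. Hence $h$ solves the linearized Ricci-flat equation. For every $\delta<c-2$, the function $r^{-\delta}$ is a supersolution of $\Delta+Cr^{-c}$ near infinity. The maximum principle then improves the decay of $h$ to $O(r^{-\delta})$ for every such $\delta$. Fix $\delta>\max\{c-3,\frac{c-2}2\}$.

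We may assume that $h$ lies in one isotypic component for the group generated by $O(c)$ and $\tau\mapsto-\tau$, and that this is not the component named in (b). It is enough to show that $h=\mathcal L_\xi g$ for a smooth circle-invariant field $\xi$ of the same type, with $\xi=O(r^\gamma)$ for some $\gamma<1$.

Indeed, such a $\xi$ is harmonic, because $h$ is trace-free and divergence-free. Its Cartesian components then have Euclidean Laplacian $O(r^{\gamma-c})$, so $\xi$ tends to a constant vector at infinity. By the assumption on the type, this vector is a multiple of the Killing field $\partial_\tau$. After subtracting it, (a) gives $\xi=0$.

**Tensors odd in $\tau$.** Here $h=2u^2\,d\tau\odot a$, where $a$ is a smooth 1-form on $\mathcal S_c$ annihilating $\partial_\tau$. On the quotient by the circle, the linearized equation reads $\delta(u^3da)=0$. Pair it with $a$ and integrate. There is no boundary term at the horizon, where $u=0$. There is none at infinity, because $2\delta>c-2$. So $da=0$, whence $a=d\phi$ and $h=\mathcal L_{\phi\partial_\tau}g$.

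Even tensors split into tensor, vector and scalar harmonics on $\mathbb S^{c-1}$. Let $\varrho=\Omega r$ be the radius of these spheres.

**Tensor harmonics.** Here $h=\phi\,\varrho^2\,\mathbb T$, where $\mathbb T$ is a transverse trace-free harmonic of degree $l\ge2$. The equation is $\Delta\phi=l(l+c-2)\varrho^{-2}\phi$. So $\phi=0$ by the maximum principle.

**Vector harmonics.** Let $\mathbb V$ be a coclosed harmonic, and let $s$ be the distance from the horizon. Subtracting a Lie derivative removes the purely angular part of $h$ and leaves $2\phi\,\varrho^2\,ds\odot\mathbb V$. The Codazzi equation of the level sets of $s$ gives $\phi\,\delta\delta^*\mathbb V=0$. So either $\phi=0$ or $\mathbb V$ is Killing. In the second case the tensor is the Lie derivative of $g$ along $-\big(\int_s^\infty\phi\big)\mathbb V$.

**Scalar harmonics of degree $l\ge2$.** Write $g=u^2d\tau^2+u^{-2/(c-2)}\check g$ and $U=\sqrt{\frac{c-1}{c-2}}\log u$. The static Ricci-flat equations become
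$$
\mathrm{Ric}(\check g)=dU\otimes dU,\qquad\check\Delta U=0.
$$
For (2.1) we have $\check g=d\rho^2+S(\rho)^2g_{\mathbb S^{c-1}}$ with $\rho>0$, and $U'=\omega S^{1-c}$ for a constant $\omega\ne0$. At the horizon, $S^{c-1}$ is comparable to $\rho$. Put $H=S'/S$.

Let $Y$ be a harmonic with eigenvalue $\lambda=l(l+c-2)$. Subtracting the Lie derivative along a smooth field of size $O(r^{1-\delta})$ removes the mixed and the trace-free angular parts of $h$. The remaining variation is
$$
\dot{\check g}=2f_1Y\,d\rho^2+2f_2Y\,S^2g_{\mathbb S^{c-1}},\qquad\dot U=f_3Y,
$$
where the $f_i$ are bounded and $O(r^{-\delta})$. The trace-free angular equation, the Codazzi equation and the Gauss equation give, respectively,
$$
f_1+(c-3)f_2=0,\qquad (c-2)(f_2'-Hf_1)=-U'f_3,
$$
$$
(c-1)(c-2)H(f_2'-Hf_1)-(c-2)(\lambda-c+1)S^{-2}f_2=U'f_3'-U'^2f_1.
$$

Put $b=S^{c-3}f_2$. The first two equations give $f_3=-(c-2)S^2b'/\omega$. The third then becomes
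$$
b''+(c+1)Hb'=\Big(\frac{\lambda-c+1}{S^2}+\frac{c-3}{c-2}\,U'^2\Big)b.
$$
The bracket is positive, so $S^{c+1}bb'$ is non-decreasing. If it were negative somewhere, then $b$ would be unbounded as $\rho\to0$, because $\int_0S^{-c-1}d\rho=\infty$. Hence $b^2$ is non-decreasing. But $b=O(r^{c-3-\delta})$ tends to zero at infinity. So $b=0$, and all $f_i$ vanish.

**Degree zero.** By Birkhoff's theorem, the quantities
$$
\varrho^{c-2}(1-|\nabla\varrho|^2)\qquad\text{and}\qquad u/|\nabla\varrho|
$$
are constant for spherically symmetric solutions, and so are their first variations along $h$. The variation of the second is zero because $h$ decays.

Smoothness at the horizon with fixed period fixes $|\nabla u|$ there. This value equals $(u/|\nabla\varrho|)\,(c-2)/(2\varrho)$. So the variation $\dot\varrho$ vanishes on the horizon, and the first quantity has zero variation as well.

The field $\xi=\dot\varrho\,\nabla\varrho/|\nabla\varrho|^2$ is therefore smooth and $O(r^{1-\delta})$. The tensor $h-\mathcal L_\xi g$ leaves $\varrho$, $|\nabla\varrho|$ and $u$ unchanged, so it vanishes.

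The only type left is that of even scalar harmonics of degree one, which is the component named in (b). ∎

## References

[An] M. T. Anderson, Dehn filling and Einstein metrics in higher dimensions, *J. Differential Geom.* 73 (2006).

[BB] L. Bérard-Bergery, Sur de nouvelles variétés riemanniennes d'Einstein, *Publ. Inst. Élie Cartan* 6 (1982).

[Be] A. L. Besse, *Einstein Manifolds*, Springer, 1987.

[Bö] C. Böhm, Inhomogeneous Einstein metrics on low-dimensional spheres and other low-dimensional spaces, *Invent. Math.* 134 (1998).

[BG] C. P. Boyer and K. Galicki, *Sasakian Geometry*, Oxford University Press, 2008.

[BL] K. Broder and R. A. Lafuente, $T^2$-invariant Einstein metrics on closed 4-manifolds, arXiv:2610.18219.

[Ch] H. Chi, Positive Einstein metrics with $\mathbb S^{4m+3}$ as principal orbit, arXiv:2210.13216.

[CS] A. C.-P. Chu and D. Stern, A variational construction for Einstein metrics on connected sums of $S^2\times S^2$, arXiv:2610.29882.

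[GL] R. Gregory and R. Laflamme, Black strings and $p$-branes are unstable, *Phys. Rev. Lett.* 70 (1993).

[GPY] D. J. Gross, M. J. Perry and L. G. Yaffe, Instability of flat space at finite temperature, *Phys. Rev. D* 25 (1982).

[IK] A. Ishibashi and H. Kodama, Stability of higher-dimensional Schwarzschild black holes, *Prog. Theor. Phys.* 110 (2003).

[Ko] J. Kollár, Einstein metrics on connected sums of $S^2\times S^3$, *J. Differential Geom.* 75 (2007).

[LS] M. Li and S. Sun, Compact toric Einstein four-manifolds, arXiv:2610.10425.

[LPP] H. Lü, D. N. Page and C. N. Pope, New inhomogeneous Einstein metrics on sphere bundles over Einstein–Kähler manifolds, *Phys. Lett. B* 593 (2004).

[MMP] F. Mahmoudi, R. Mazzeo and F. Pacard, Constant mean curvature hypersurfaces condensing on a submanifold, *Geom. Funct. Anal.* 16 (2006).

[Oz] T. Ozuch, Positive Einstein metrics on infinitely many four-manifolds, arXiv:2610.08052.

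[Pa] D. N. Page, A compact rotating gravitational instanton, *Phys. Lett. B* 79 (1978).

[SY] J.-P. Sha and D. Yang, Positive Ricci curvature on the connected sums of $S^n\times S^m$, *J. Differential Geom.* 33 (1991).

[WZ] M. Y. Wang and W. Ziller, Einstein metrics on principal torus bundles, *J. Differential Geom.* 31 (1990).
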